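\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\EX}{\mathbb E}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}

\title{$(1+\eps)$-Approximate Flow Sparsifiers of Near-Linear Size\\ for Minor-Free Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flow sparsifier of quality $q$ for a network $G$ with $k$ terminals is a network that routes the same multicommodity demands between the terminals, up to a factor $q$. Andoni, Gupta and Krauthgamer asked how small it can be when $q=1+\eps$, and obtained polynomial size for quasi-bipartite networks. We determine the dependence on $k$, up to polylogarithmic factors, for every graph family that excludes a fixed minor.
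\begin{itemize}
\item Every $K_h$-minor-free network has a flow sparsifier of quality $1+\eps$ with $k(\log k)^{O(1)}f(h,\eps)$ vertices and edges.
\item Every network obtained by gluing any number of $K_h$-minor-free networks at their terminals has a flow sparsifier of quality $1+\eps$ with $k^5f(h,\eps)$ vertices. This class contains the quasi-bipartite networks.
\end{itemize}
The bounds do not depend on the size of $G$ or on its capacities. The function $f$ is doubly exponential in a power of $h/\eps$.
\end{abstract}

\section{Introduction}

A large network often interacts with its surroundings only through a few vertices, its \emph{terminals}. One would then like to replace it by a small network that behaves in the same way at the terminals. For routing, the relevant notion is a \emph{flow sparsifier} \cite{Moi09,LM10}. This is a network $H$ containing the $k$ terminals of $G$, such that every demand routable in $G$ is routable in $H$, and every demand routable in $H$ is routable in $G$ after scaling down by a factor $q$, the \emph{quality}. Every flow sparsifier is also a \emph{cut sparsifier}, meaning that it preserves the minimum cut for each bipartition of the terminals within the same factor.

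The basic problem is to understand how quality trades against size. If $H$ has no vertices besides the terminals, the best quality is $O(\log k/\log\log k)$ and $\tilde\Omega(\sqrt{\log k})$ \cite{LM10,MM16}. Constant quality is possible with size depending on the total capacity at the terminals \cite{Chu12}. Andoni, Gupta and Krauthgamer \cite{AGK14} asked for quality $1+\eps$ with size depending only on $k$ and $\eps$. They achieved size $\mathrm{poly}(k/\eps)$ for quasi-bipartite networks, in which no two non-terminals are adjacent. Later work found obstacles in general networks. With six terminals, exact sparsifiers can require unbounded size \cite{KM23}, and so can $(1+\eps)$-sparsifiers obtained by contraction \cite{CT24}. Convex combinations of contractions of near-linear size can require quality $(\log k)^{\Omega(1)}$ \cite{CTY26}.

This leads to the question of which graph structure permits small sparsifiers of quality $1+\eps$. For a fixed excluded minor, constant quality is possible with no extra vertices \cite{LM10,EGK14}. For treewidth $w$, quality $O(\log w/\log\log w)$ is possible with $O(kw)$ vertices \cite{AGK14,DKV24}. Small exact sparsifiers exist for series-parallel networks and for planar networks with all terminals on one face \cite{AGK14,GHP20}. In arbitrary planar networks, preserving even the cuts exactly can require size $2^{\Omega(k)}$ \cite{KPZ19}. The result closest to ours is due to Chen and Tan \cite{CT25}, who used planar duality to obtain $(1+\eps)$ \emph{cut} sparsifiers of size $k\cdot\mathrm{poly}(\log k/\eps)$ for \emph{planar} networks.

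\subsection{Results}

Throughout, $f(h,\eps)$ denotes a function of the form $\exp\exp\big((h/\eps)^{O(1)}\big)$, and all hidden constants are absolute.
\begin{itemize}
\item Our main theorem gives every $K_h$-minor-free network a flow sparsifier of quality $1+\eps$ with $k(\log k)^{O(1)}f(h,\eps)$ vertices and edges. (See Theorem~\ref{thm:main}.) We know of no earlier published bound polynomial in $k$ for this class, even for cut sparsifiers.
\item For gluings of arbitrarily many $K_h$-minor-free networks at their terminals, we obtain quality $1+\eps$ with $k^5f(h,\eps)$ vertices. (See Theorem~\ref{thm:poly}.) A quasi-bipartite network is a gluing of stars.
\end{itemize}

Excluding a minor is the weakest restriction on the underlying graph alone that can help. If a family contains every graph as a minor, then very large and very small capacities let its networks approximate any network whatsoever.

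The results have two limitations. They are existential, and the main one uses a fixed-point theorem. Also, the dependence on $\eps$ is far worse than the polynomial dependence in \cite{AGK14,CT25}.

\subsection{Techniques}

\begin{enumerate}
\item \emph{Fractional clumping.} Our base case is a network with a bounded number of terminals. We follow the clumping method of \cite{AGK14}, but send each vertex to a distribution over clumps, which avoids the obstacle of \cite{CT24}. The distributions come from averaging over a convex body, as in Begun's proof of Bourgain's almost-extension theorem \cite{Beg99}.

\item \emph{Separators with few portals.} For given edge lengths, we find a balanced cut whose edges can be rerouted cheaply through a few vertices, called portals. The proof adapts the separator argument of Alon, Seymour and Thomas \cite{AST90}, and the recursion follows Frederickson \cite{Fre87}. Cohen-Addad, Le, Pilipczuk and Pilipczuk \cite{CLPP23} used separators with portals to embed minor-free metrics into graphs of polylogarithmic treewidth. Their bounds depend on the size and aspect ratio of the graph. We avoid this by measuring distance at each vertex relative to the radius of a ball of prescribed volume, as in density nets \cite{CDG06}.

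\item \emph{Merging through a fixed point.} The usual minimax argument \cite{Rac08,Moi09,LM10} produces a convex combination of many networks, and its size is the sum of their sizes. We show how to make these networks share their portals and their pieces. The argument borrows exponential shifts from the construction of sparse partitions \cite{MPX13,Fil20}, and exponentially decaying demands from length-constrained expanders \cite{HRG22}.
\end{enumerate}

\subsection{Outline of the Near-Linear Construction}

By duality, a sparsifier must be cheap for every assignment of lengths to the edges of $G$. Think of $G$ as a large grid. For one length function, we can cut the grid along well-chosen lines and reroute the cut edges through portals at little cost. This leaves $O(k)$ pieces with few portals each, and the base case sparsifies each piece. The same lines are bad for a length function concentrated near them, so we must average over many divisions. Sampling reduces their number to a polynomial in $k$, and this gives the polynomial bound.

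Divisions adapted to different length functions have unrelated portals. We therefore use Kakutani's theorem to find a good average in which all divisions are adapted to \emph{one} length function. Their portals can then be taken from one set of $O(k\log k)$ portals, each spread over a neighborhood in $G$.

Pieces that use the same set of portals can be sparsified together, but many different sets may occur. To control them, we intersect polylogarithmically many independent divisions. A portal that serves a vertex in all of them almost surely serves that vertex in nearly every division. A fixed small sample of divisions then supplies all the sets we need.

\section{Preliminaries}

A \emph{$k$-terminal network} is an undirected graph $G=(V,E,c)$ with edge capacities and a set $T$ of $k\ge2$ terminals. Its \emph{demand polytope} $\D(G)\subseteq\R_+^{\binom T2}$ consists of the demands routable by a fractional multicommodity flow. A network $H$ containing $T$ is a \emph{flow sparsifier of quality $q$} if $\D(G)\subseteq\D(H)\subseteq q\D(G)$.

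Parallel edges can be merged, edges of capacity zero deleted, and components sparsified separately. So we may assume, when convenient, that $G$ is simple and connected with positive capacities. We also assume $0<\eps\le1/8$ and $h\ge4$. Subdividing edges and adding pendant edges preserve $K_h$-minor-freeness. It suffices to prove quality $1+O(\eps)$ and then rescale $\eps$.

\paragraph{The dual norm.}
A length function $\ell\in\R_+^E$ has \emph{volume} $\vol(\ell)=\sum_ec_e\ell_e$ and shortest-path distance $d_\ell$, written $d$ when $\ell$ is clear. For $D\in\R^{\binom T2}$, linear programming duality gives
\[
\|D\|_G:=\max_{\mathbf d\in\D(G)}\sum_{st}\mathbf d_{st}|D_{st}|
=\min\big\{\vol(\ell):\ d_\ell(s,t)\ge|D_{st}|\text{ for all }st\big\}.
\]
This is a seminorm, monotone in each $|D_{st}|$, and it is a norm if $G$ is connected. Demand polytopes are down-monotone, so $H$ has quality $q$ exactly when $\|\cdot\|_G\le\|\cdot\|_H\le q\|\cdot\|_G$.

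The unit sphere of an $n$-dimensional norm has an $\eps$-net of size at most $(3/\eps)^n$. A seminorm that is at most $1+O(\eps)$ on this net is at most $1+O(\eps)$ on the sphere. If it is $1\pm O(\eps)$ on the net, it is $1\pm O(\eps)$ on the sphere.

\paragraph{Gluing.}
A \emph{gluing} of networks $G_1,G_2,\dots$ is their union, where they share only terminals. The Composition Lemma \cite[Lemma 5.2]{AGK14} states that replacing each $G_i$ by a sparsifier of quality $q$ gives a sparsifier of quality $q$ for the gluing. We often apply it after declaring additional vertices to be terminals. The next lemma is a dual form of the importance sampling in \cite[Section 6]{AGK14}.

\begin{lemma}\label{lem:sample}
If $G$ is a gluing of networks $G_i$ with $k$ terminals in total, then $G$ has a sparsifier of quality $1+O(\eps)$ that is a gluing of $O(k^4/\eps^3)$ rescaled copies of networks $G_i$.
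\end{lemma}
\begin{proof}
Regard every $G_i$ as having terminal set $T$. Put $N_i=\|\cdot\|_{G_i}$ and $N=\sum_iN_i$. Splitting paths at terminals shows that $\|D\|_G$ is the minimum of $N(D')$ over pseudometrics $D'\ge|D|$ on $T$. So it suffices to preserve $N$ within $1\pm O(\eps)$ and then scale the capacities up.

Let $\mathbf e_{st}$ be the standard basis, and discard the coordinates with $N(\mathbf e_{st})=0$. On the remaining $n\le k^2$ coordinates, $N$ is a norm. Let $\sigma_i=\sum_{st}N_i(\mathbf e_{st})/N(\mathbf e_{st})$, so that $\sum_i\sigma_i=n$. Monotonicity gives $N_i(D)\le\sum_{st}|D_{st}|N_i(\mathbf e_{st})\le\sigma_iN(D)$. Draw $m$ independent indices with probabilities $\sigma_i/n$, and scale each chosen $G_i$ by $n/(m\sigma_i)$. If $N(D)=1$, the sampled sum has mean $1$ and independent terms in $[0,n/m]$. By the Chernoff bound it lies outside $1\pm\eps$ with probability at most $2e^{-\eps^2m/(3n)}$. A union bound over an $\eps$-net succeeds with $m=O(n^2/\eps^3)$.
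\end{proof}

\paragraph{Radii and centers.}
Fix positive edge lengths, vertex masses $\mu\ge0$, and $0<\theta\le\mu(V)$. The \emph{$\theta$-radius} $r_\theta(v)$ is the least radius at which the closed ball around $v$ has mass at least $\theta$. It is a $1$-Lipschitz function of $v$, and the open ball of that radius has mass less than $\theta$.

\begin{lemma}\label{lem:centers}
There is a set $P$ of at most $\mu(V)/\theta$ vertices, called $\theta$-centers, with $d(v,P)\le2r_\theta(v)$ for all $v$.
\end{lemma}
\begin{proof}
Scan the vertices by increasing $\theta$-radius. Keep a vertex if its closed ball is disjoint from the balls kept so far.
\end{proof}

\section{The Fractional Clumping Method}

This section provides the base case, which needs no assumption on the graph.

\begin{theorem}\label{thm:base}
Every $p$-terminal network has a flow sparsifier of quality $1+\eps$ with $\exp(\eps^{-O(p^2)})$ vertices.
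\end{theorem}

Let $n=\binom p2$ and $\Gamma=2p/\eps$. Call a vector $D\ge0$ \emph{narrow} if its nonzero entries are within a factor $\Gamma^n$ of each other.

\begin{claim}\label{cl:narrow}
Every $D\ge0$ is a sum of at most $n$ narrow vectors $D^i$ with $(1-\eps)\sum_i\|D^i\|_G\le\|D\|_G$.
\end{claim}
\begin{proof}
Sort the nonzero entries, and start a new class whenever consecutive entries have ratio above $\Gamma$. Let $D^i$ keep the $i$-th class, with least entry $a_i$ and greatest entry $b_i$. The intervals $I_i=[a_i/\Gamma,b_i]$ are disjoint. Take an optimal $\ell$ for $D$, and view edges as line segments. Let $\ell^i_e$ be the length of the part of $e$ whose distance from $T$ lies in $I_i$. Then $\sum_i\ell^i\le\ell$.

It remains to show that an $s$--$t$ path with $st$ in class $i$ has $\ell^i$-length at least $(1-\eps)D_{st}$. If the path gets farther than $b_i$ from $T$, its $\ell^i$-length is at least $b_i-a_i/\Gamma$, which suffices. Otherwise its uncounted parts lie in the $p$ balls of radius $a_i/\Gamma$ around the terminals. Follow the path, and on entering a ball, go through its center to the last point of the path in that ball. This shows that $d_\ell(s,t)$ exceeds the $\ell^i$-length by at most $2pa_i/\Gamma\le\eps D_{st}$.
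\end{proof}

Let $R=\lceil p/\eps\rceil$. For $x\in\R^p$, let $K_x$ be the law of $\lfloor x+X\rfloor$, where $X$ is uniform in $[0,R]^p$.

\begin{claim}\label{cl:couple}
The laws $K_x$ and $K_{x+w}$ have a coupling with expected $\ell_\infty$-distance at most $(1+\eps)\|w\|_\infty$.
\end{claim}
\begin{proof}
Each line parallel to $w$ meets the cubes $x+[0,R]^p$ and $x+w+[0,R]^p$ in intervals of equal length. Fix their common part, and translate the rest of the first interval onto the rest of the second. This couples uniform points $Y,Y'$ of the two cubes. The difference $Y'-Y$ is a nonnegative multiple of $w$ and has mean $w$, so $\EX\|Y'-Y\|_\infty=\|w\|_\infty$. Also $\Pr[Y\ne Y']\le\|w\|_1/R\le\eps\|w\|_\infty$. Rounding adds at most $1$ to the distance, and only when $Y\ne Y'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
Apply Claim~\ref{cl:narrow} to the absolute values of an $\eps$-net for $\|\cdot\|_G$. This gives $m\le n(3/\eps)^n$ narrow vectors $D^1,\dots,D^m$. It suffices to find $H$ with $\D(G)\subseteq\D(H)$ and $\|D^i\|_H\le(1+O(\eps))\|D^i\|_G$ for all $i$. Rescale each $D^i$ so that its least nonzero entry is $a=p(R+1)/\eps$. Its entries are then at most $b=a\Gamma^n$. Take an optimal length function $\ell^i$ for $D^i$, and put $\phi_i(v)=(\min\{d_{\ell^i}(v,t),b\})_{t\in T}$.

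Give each vertex $v$ a random \emph{state}, the tuple of independent samples from $K_{\phi_1(v)},\dots,K_{\phi_m(v)}$. For each edge, couple the states of its ends by using Claim~\ref{cl:couple} independently for each $i$. Then replace the state of every terminal $t$ by $t$ itself. The vertices of $H$ are the possible states. An edge $e$ of $G$ contributes to the edge $xx'$ of $H$ the capacity $c_e$ times the probability that its ends have states $\{x,x'\}$. The number of vertices is at most $p+(b+R+1)^{pm}=\exp(\eps^{-O(p^2)})$.

The couplings along a path have consistent marginals, so they define a Markov chain. This turns every flow path of $G$ into a random walk in $H$ between the same terminals, and the expected loads respect the capacities. Hence $\D(G)\subseteq\D(H)$.

Fix $i$. Associate with a tuple $x$ the one-point set $\{x_i\}$. Associate with a terminal $t$ the cube $\phi_i(t)+[-1,R]^p$, which contains $\phi_i(t)$ and the support of $K_{\phi_i(t)}$. Let the length of an edge of $H$ be the $\ell_\infty$-distance between the sets of its ends. Since $\phi_i$ is $1$-Lipschitz, the volume is at most $(1+\eps)\vol(\ell^i)$. A simple $s$--$t$ path visits at most $p$ terminals. So if $D^i_{st}>0$, its length is at least
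\[
\|\phi_i(s)-\phi_i(t)\|_\infty-p(R+1)\ge D^i_{st}-\eps a\ge(1-\eps)D^i_{st}.\qedhere
\]
\end{proof}

\section{Separators with Few Portals}

The next lemma is the only place where the excluded minor is used. In its applications, $\rho(v)$ bounds the distance from $v$ to a portal, up to a constant. For a function $\rho$ on vertices and an edge $e=uv$, we write $\rho(e)=\min\{\rho(u),\rho(v)\}$.

\begin{lemma}[Separator Lemma]\label{lem:sep}
Let $G$ be a connected $K_h$-minor-free graph with capacities $c\ge0$, lengths $\ell>0$, and vertex masses $\mu\ge0$. Suppose $\mu(V)=M$ and $\vol(\ell)\le2M$, and let $0<\theta\le M/100$. Let $\rho:V\to(0,\infty)$ be $1$-Lipschitz. Assume that for every $v$, the open ball of radius $\rho(v)$ around $v$ has mass at most $\theta$, and the edges meeting it have volume at most $3\theta$. Then $V$ splits into two sides, each of mass at most $2M/3$, such that
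\[
\sum_{e\text{ cut}}c_e\,\rho(e)\le50h^2\sqrt{M\theta}.
\]
\end{lemma}

For an edge set $F$, let $\cost(F)=\sum_{e\in F}c_e\rho(e)$. Put $\beta=50h\sqrt{M\theta}$.

\begin{claim}\label{cl:dich}
Let $C\subseteq V$ be connected, and let $A_1,\dots,A_j\subseteq C$ be nonempty, with $1\le j\le h$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some connected $X\subseteq C$ meets every $A_i$ and has $\mu(X)\le M/2$, and $F=E(X,C\setminus X)$ has cost at most $\beta$.
\item[(ii)] Some edge set $F$ has cost at most $\beta$, and no component of $G[C]-F$ meets every $A_i$.
\end{enumerate}
\end{claim}
\begin{proof}
Define the \emph{relative length} of $e$ as $\ell_e/\rho(e)$, and let $\lambda=\sqrt{M/\theta}\ge10$. We use two observations. First, let $\phi$ be $1$-Lipschitz for relative length on $G[C]$, and cut $G[C]$ at a level of $\phi$ chosen uniformly from an interval of length $b$. Then an edge $e$ contributes at most $c_e\ell_e/b$ to the expected cost. Second, a nontrivial walk from $v$ of relative length below $1/2$ has length $L<(\rho(v)+L)/2$. It therefore stays in the open ball of radius $\rho(v)$.

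Let $\phi_i(v)$ be the least relative length of a walk in $G[C]$ that visits $A_1,\dots,A_i$ in order and ends at $v$. Suppose $\min\phi_j\ge\lambda$. Choose $\alpha$ uniformly in $(0,\lambda)$, and let $F$ consist of the edges of $G[C]$ that leave some set $\{\phi_i\le\alpha\}$. Its expected cost is at most $2jM/\lambda\le\beta$. We have $\phi_1=0$ on $A_1$ and $\phi_{i+1}\le\phi_i$ on $A_{i+1}$. By induction, a component of $G[C]-F$ meeting every $A_i$ would lie in $\{\phi_j\le\alpha\}$, which is empty. So (ii) holds.

Otherwise some walk of relative length below $\lambda$ meets every $A_i$. Mark at most $4\lambda+1$ of its vertices so that all its vertices are at relative distance below $1/4$ from a marked one. Choose $\alpha$ uniformly in $(0,1/4)$, and let $X$ be the set of vertices at relative distance at most $\alpha$ from the walk in $G[C]$. Then $X$ is connected and lies in the union of the open balls of the marked vertices. Hence $\mu(X)\le(4\lambda+1)\theta\le M/2$, and the expected cost of $F$ is at most $4(4\lambda+1)\cdot3\theta\le\beta$. So (i) holds.
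\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
A \emph{configuration} consists of disjoint, connected, pairwise adjacent sets $X_1,\dots,X_j$ and a component $C$ of $G-\bigcup_iX_i$, such that $\mu(C)>2M/3$ and $\cost(E(X_i,C))\le\beta$ for all $i$. One example is $j=0$ and $C=V$. Always $j<h$, since $G$ has no $K_h$ minor. Choose a configuration with $|C|$ minimum, and discard the sets $X_i$ that are not adjacent to $C$.

Apply Claim~\ref{cl:dich} with $A_i$ the set of neighbors of $X_i$ in $C$. If $j=0$, use the single set $C$ instead, in which case (i) must hold. Suppose that a component $C'$ of $G[C]-F$ has mass above $2M/3$. We derive a contradiction in both cases.

In case (i), $C'$ is a component of $G[C]-X$. Then $X_1,\dots,X_j,X$ and $C'$ form a smaller configuration.

In case (ii), $C'$ misses some $A_i$. Replace $X_i$ by the component $X_i'$ of $G-C'-\bigcup_{i'\ne i}X_{i'}$ that contains it. Note that $A_i\subseteq X_i'$. Let $C''$ be the component containing $C'$ after the new sets are removed, so that $C''\subseteq C\setminus A_i$. By the definition of $X_i'$, an edge from $X_i'$ to $C''$ must end in $C'$. Its other end is not in $X_i$, because $C'$ misses $A_i$, so that end lies in $C$. The edge thus belongs to $F$, and again we have a smaller configuration.

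So every component of $G[C]-F$ has mass at most $2M/3$, and so does $V\setminus C$. These sets can be grouped into two sides of mass at most $2M/3$ each. The cut edges lie in $F\cup\bigcup_iE(X_i,C)$, and their cost is at most $h\beta$.
\end{proof}

\section{Sparsifiers of Polynomial Size}

\begin{theorem}\label{thm:poly}
Every gluing of $K_h$-minor-free networks with $k$ terminals in total has a flow sparsifier of quality $1+\eps$ with $k^5f(h,\eps)$ vertices.
\end{theorem}

We first treat one connected $K_h$-minor-free network $G$ and one length function. When an edge is subdivided, each segment receives a fixed fraction of its length. In this way every length function of $G$ induces one on the subdivision.

A \emph{piece} is a copy of a subdivision of $G$ with its own nonnegative capacities and its own terminal set. A \emph{model} of $G$ is a gluing $H$ of pieces in which only copies of the same point are identified, one copy of each $t\in T$ is a terminal representing $t$, and $\D(G)\subseteq\D(H)$ with respect to $T$. Every length function $\ell$ of $G$ induces lengths on $H$. Their volume $\vol_H(\ell)$ is linear in $\ell$, and the distances they give on $T$ are at least $d_\ell$.

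\begin{lemma}\label{lem:model}
For every $\ell>0$ there is a model $H$ with $\vol_H(\ell)\le(1+\eps)\vol(\ell)$ that has at most $3k$ pieces, each with at most $p=O(h^6/\eps^3)$ terminals.
\end{lemma}
\begin{proof}
Scale $\ell$ so that $\vol(\ell)=k$. The \emph{weight} of a piece is its number of terminals plus its volume. Start with $G$, of weight $2k$, and repeatedly split any piece of weight $M>p$ as follows.

Let the piece have capacities $c'$ and terminals $T'$. Put $\theta=M^{1/3}$ and $\mu(v)=\mathbf 1[v\in T']+\frac12\sum_{e\ni v}c'_e\ell_e$. For sufficiently small $\eta>0$, after subdividing into segments shorter than $\eta$, every ball of radius $\eta$ has mass at most $2<\theta$. So we may assume that $\rho=r_\theta$ satisfies $\rho(e)\ge\ell_e$ for all $e$. Lemma~\ref{lem:sep} gives sides $V_1,V_2$ with $\sum_{e\text{ cut}}c'_e\rho(e)\le50h^2M^{2/3}$. Let $P$ be a set of at most $M^{2/3}$ $\theta$-centers.

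Create two children, glued at $P$. Child $i$ has terminals $(T'\cap V_i)\cup P$. It starts with the capacities $c'$ on edges inside $V_i$, and zero elsewhere. For each cut edge $e=u_1u_2$ with $u_i\in V_i$, choose $z\in P$ within distance $2\rho(e)$ of one end. In child $i$, add capacity $c'_e$ along a shortest $u_i$--$z$ path. These two paths replace $e$, so the glued children route every demand that the parent routes.

The two paths have total length at most $\ell_e+4\rho(e)$, and each has length at most $3\rho(e)$. With $C_h=202h^2$, the weights of the children therefore satisfy
\[
M_1+M_2\le M(1+C_hM^{-1/3}),\qquad M_i\le2M/3+C_hM^{2/3}\le3M/4,
\]
provided $p\ge(12C_h)^3$. Along any branch of the recursion, the weights of the split pieces exceed $p$ and decrease geometrically. So the product of the factors $1+C_hM^{-1/3}$ along a branch is at most $\exp(11C_hp^{-1/3})$. This is at most $1+\eps/2$ for a suitable $p=O(h^6/\eps^3)$. The final pieces thus have total weight at most $(2+\eps)k$. They have at least $k$ terminals in total, so their volume is at most $(1+\eps)k$. Each has a terminal, so there are at most $3k$ of them.
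\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Consider first one connected $K_h$-minor-free network. For each model $H$ with at most $3k$ pieces of at most $p$ terminals, write $\vol_H(\ell)=\sum_ey^H_ec_e\ell_e$, where $y^H\ge0$. We claim that some finite convex combination of the vectors $y^H$ has all coordinates below $1+2\eps$. If not, a separating hyperplane gives a probability vector $w$ with $\langle w,y^H\rangle\ge1+2\eps$ for all $H$. The lengths defined by $c_e\ell_e=w_e+\eta$ then contradict Lemma~\ref{lem:model} for small $\eta>0$.

Scale these models by their coefficients and glue them at $T$. The result routes all of $\D(G)$, and its volume under any $\ell$ is at most $(1+2\eps)\vol(\ell)$. So it has quality $1+2\eps$. Apply Theorem~\ref{thm:base} to every piece. By the Composition Lemma, each model now has at most $kf(h,\eps)$ vertices and the quality is $1+O(\eps)$.

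For a gluing, do this for each component of each glued network. We obtain a gluing at $T$ of networks with at most $kf(h,\eps)$ vertices each. Lemma~\ref{lem:sample} completes the proof.
\end{proof}

\section{Sparsifiers of Near-Linear Size}

\begin{theorem}\label{thm:main}
Every $K_h$-minor-free $k$-terminal network has a flow sparsifier of quality $1+\eps$ with $k(\log k)^{O(1)}f(h,\eps)$ vertices and edges.
\end{theorem}

We reduce to a near-linear number of instances of Theorem~\ref{thm:poly}, each with polylogarithmically many terminals. For a sufficiently large constant $C_0$, set
\[
\Lambda=\lceil\log_2 4k\rceil,\qquad\gamma=\frac{\eps}{C_0\Lambda^5},\qquad
J=\Big\lceil\frac1\gamma\ln\frac{4k}\gamma\Big\rceil,\qquad\delta=\frac\gamma J.
\]
We call a quantity \emph{polylogarithmic} if it is at most $(h\Lambda/\eps)^{O(1)}$.

\subsection{Preliminaries}

Let $\Delta$ be the compact convex set of length functions with $\vol(\ell)=k$ and $c_e\ell_e\ge k/(2|E|)$ for all $e$. Every length function of volume $k$ is at most twice some member of $\Delta$.

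Subdivide every edge into $N$ equal segments, for a large $N$. From now on, vertices and edges are those of the subdivision, and all length functions are induced from the original graph. For $\ell\in\Delta$, define masses $\mu(v)=\mathbf 1[v\in T]+\frac12\sum_{e\ni v}c_e\ell_e$, which sum to $2k$. Define the \emph{scale} of $v$ as
\[
r(v)=\min\Big\{\sum_y\nu(y)\,d(v,y):\ \nu\text{ is a probability distribution with }\nu\le\mu\Big\},
\]
and let $\nu_v$ be a minimizer. This is a form of the distance to a measure \cite{CCM11}. The function $r$ is $1$-Lipschitz and vanishes on $T$. It is continuous in $\ell$, because $r(v)=\int_0^\infty\max\{0,1-\mu\{y:d(v,y)\le u\}\}\,du$.

We choose $N$ so large that the following hold for all $\ell\in\Delta$.
\begin{enumerate}
\item[(S1)] Every vertex has mass at most $3/2$, no two terminals are adjacent, and the edges incident to terminals have total volume at most $\delta k$.
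\item[(S2)] If $x$ is a non-terminal end of $e$, then $\ell_e\le2r(x)$. In particular $r(x)>0$, and the scales of adjacent non-terminals differ by a factor of at most $3$.
\end{enumerate}
Property (S1) is immediate for large $N$. For (S2), there is an $\eta>0$, independent of $\ell$ and of large $N$, such that the non-terminals in any ball of radius $\eta$ have mass at most $1/2$. Hence $r(x)\ge\frac12\min\{\eta,d(x,T)\}$. For large $N$, both $\eta$ and $d(x,T)$ are at least the length of every edge at $x$. None of our size bounds depends on $N$.

\subsection{Divisions}

A \emph{division} consists of a partition of $V$ into at most $k$ parts, a set $P(R)\subseteq V$ of at most $b$ vertices for each part $R$, and a set $U$ of \emph{exceptional} non-terminals. It is \emph{valid for $\ell$} if
\begin{enumerate}
\item[(D1)] $d(x,P(R))<33r(x)$ for every part $R$ and every non-terminal $x\in R\setminus U$; and
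\item[(D2)] $\mu(U)<\delta k$ and $\sum_{e\text{ cut}}c_er(e)<\delta k$.
\end{enumerate}

\begin{lemma}\label{lem:div}
For a polylogarithmic $b$, every $\ell\in\Delta$ has a valid division.
\end{lemma}
\begin{proof}
Let $\kappa=\lceil(601h^2\Lambda/\delta)^2\rceil$. Starting from $V$, recursively split each set $X$ of mass $M>2\kappa$ as follows. Put $\theta=M/\kappa>2$. Let $r_X$ be the $\theta$-radius in $G$ for the masses $\mu$ restricted to $X$, and let $P_X$ be a set of at most $\kappa$ centers. We have $r_X\ge r$, and $r_X>0$ by (S1).

Define auxiliary capacities $\hat c$, starting with $c$ on the edges inside $X$ and zero elsewhere. For each non-terminal $x\in X$ with $r_X(x)>16r(x)$, and each $y$ with $d(x,y)\le4r(x)$, add capacity $\mu(x)\nu_x(y)/r(x)$ along a shortest $x$--$y$ path. The paths of $x$ add volume at most $\mu(x)$, so the total volume is at most $2M$.

Let $\rho=r_X/3$. If a path of $x$ meets the open ball of radius $\rho(v)$ around $v$, then
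\[
d(x,v)<\frac{r_X(v)}3+\frac{r_X(x)}4\le\frac{r_X(v)}3+\frac{r_X(v)+d(x,v)}4,
\]
and so $d(x,v)<r_X(v)$. Such vertices $x\in X$ have total mass less than $\theta$. The edges meeting this ball therefore have $\hat c$-volume at most $2\theta+\theta$. Lemma~\ref{lem:sep}, applied to $G$ with the restricted masses, gives a cut with $\sum_{e\text{ cut}}\hat c_er_X(e)\le150h^2M/\sqrt\kappa$. Split $X$ along this cut.

There are at most $2\Lambda$ levels of splitting. Each side receives at least a third of the mass, so there are at most $k$ final parts. The costs of all the cuts sum to
\[
\Sigma\le600h^2\Lambda k/\sqrt\kappa<\delta k.
\]
Since $r\le r_X$, this proves the second half of (D2).

For a final part $R$, let $P(R)$ consist of the sets $P_X$ for its proper ancestors $X$, together with a set of $\frac14$-centers for $\mu$ restricted to $R$. Then $|P(R)|\le b:=(2\Lambda+8)\kappa$. Let $U$ consist of the non-terminals that violate the inequality in (D1).

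Consider $x\in U\cap R$. By Lemma~\ref{lem:centers}, $r_X(x)>16r(x)$ for every proper ancestor $X$. For the same reason, the vertices of $R$ within distance $4r(x)$ of $x$ have mass less than $1/4$. By Markov's inequality, $\nu_x$ gives probability at least $3/4$ to the vertices within that distance. So it gives probability at least $1/2$ to those among them that are outside $R$. Each such $y$ is separated from $x$ at some ancestor $X$. The $x$--$y$ path added there contains a cut edge $e$, and $r_X(e)\ge r_X(x)-4r(x)\ge12r(x)$. This contributes at least $12\mu(x)\nu_x(y)$ to $\Sigma$. Hence $6\mu(U)\le\Sigma$, which proves the first half of (D2).
\end{proof}

\subsection{Labels}

The next lemma gives each vertex a random nearby label. The labels do not depend on any division. Even so, property (L2) will imply that the non-exceptional vertices of any part use only a few labels. Put $\tau(x)=210\Lambda\,r(x)$.

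\begin{lemma}\label{lem:labels}
For every $\ell\in\Delta$ there are a set $Z\supseteq T$ of at most $4k$ vertices with $d(x,Z)\le4r(x)$ for all $x$, lists $\cL(w)\subseteq Z$ of size at most $100\Lambda^2$ for $w\in Z$, and a random map $\psi:V\setminus T\to Z$, such that:
\begin{enumerate}
\item[(L1)] $d(x,\psi(x))\le\tau(x)$ always;
\item[(L2)] if $w\in Z$ and $d(x,w)\le70r(x)$, then $\psi(x)\in\cL(w)$ always;
\item[(L3)] $\Pr[\psi(x)\ne\psi(y)]\le C_1\Lambda^3\ell_{xy}/r(x)$ for adjacent non-terminals $x,y$, where $C_1$ is an absolute constant.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be a set of $\frac12$-centers. Markov's inequality gives $r_{1/2}\le2r$, so $d(x,Z)\le4r(x)$ and $T\subseteq Z$. Draw independent integers $\xi_z\ge0$ for $z\in Z$, with $\Pr[\xi_z\ge j]=2^{-j}$, and put
\[
\cL(w)=\{z\in Z:\ \xi_z\ge\xi_{z'}-3\text{ for all $z'\in Z$ with }d(w,z')\le d(w,z)\}.
\]
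Fix $w$ and $j$, and scan the vertices with $\xi_z\ge j$ by increasing distance from $w$. Each has $\xi_z\ge j+4$ with probability $1/16$, independently. After this happens once, no further vertex with $\xi_z=j$ enters the list. So the list has more than $50\Lambda$ such vertices with probability at most $(15/16)^{50\Lambda}\le2^{-4\Lambda}$. By a union bound, we can fix $\xi$ so that all $\xi_z<2\Lambda$ and all lists have size at most $100\Lambda^2$.

Now draw independent uniform $\zeta_z\in[0,1]$, and let $\psi(x)$ maximize the \emph{score}
\[
\xi_z+\zeta_z-\frac{d(x,z)}{70r(x)}.
\]
The nearest vertex of $Z$ has score at least $-1$, which gives (L1). For (L2), let $z=\psi(x)$ and suppose $d(w,z')\le d(w,z)$. Then $d(x,z')\le d(x,z)+140r(x)$, and comparing scores gives $\xi_z\ge\xi_{z'}-3$.

For (L3), let $A$ be the set of possible labels of $x$ or $y$. By (L2), $|A|\le200\Lambda^2$. By (L1), (S2) and $|r(x)-r(y)|\le\ell_{xy}$, the scores of any $z\in A$ at $x$ and at $y$ differ by at most $\eta=O(\Lambda\ell_{xy}/r(x))$. If $\psi(x)=z\ne\psi(y)$, then at $x$ the score of $z$ exceeds the best other score in $A$ by an amount in $[0,2\eta]$. Given all the $\zeta$ variables except $\zeta_z$, this has probability at most $2\eta$. Summing over $z\in A$ proves (L3).
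\end{proof}

\subsection{The Fixed Point}

For a non-terminal $x$, let $\pi_x$ be the distribution on $V$ with $\pi_x(v)$ proportional to $\mu(v)e^{-d(x,v)/\tau(x)}$. Edges cut at $x$ will be rerouted to a position whose law is dominated by a constant multiple of $\pi_x$. By Jensen's inequality for $\nu_x$, the normalizing sum is at least $e^{-r(x)/\tau(x)}\ge1/e$. So $\EX_{v\sim\pi_x}e^{d(x,v)/\tau(x)}\le2ek$, and Jensen's inequality gives
\begin{equation}\label{eq:reach}
\EX_{v\sim\pi_x}d(x,v)\le\tau(x)\ln(2ek)=O(\Lambda^2)\,r(x).
\end{equation}

Given $\ell$ and a distribution on divisions, we assign each non-terminal $x$ a \emph{budget} $a(x)=\sum_{y:\,xy\in E}c_{xy}\,\alpha(x,y)$. Here $\alpha(x,y)=1$ if $y$ is a terminal, and otherwise
\[
\alpha(x,y)=J\Pr[xy\text{ is cut}]+C_1\Lambda^3\frac{\ell_{xy}}{r(x)}\Big(6\gamma+J\Pr[x\in U]+J\Pr[y\in U]\Big).
\]
The budget will bound the expected capacity that our construction cuts at $x$. The next lemma says that, for a suitable $\ell$, all budgets can be routed at small cost under \emph{every} length function.

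\begin{lemma}\label{lem:fixed}
There are $\ell\in\Delta$, a distribution on divisions valid for $\ell$, and random $x$--$v$ paths $Q_{xv}$, such that every length function $\ell'$ satisfies
\[
\sum_{x\notin T}a(x)\sum_v\pi_x(v)\,\EX\ell'(Q_{xv})\le2\eps\vol(\ell').
\]
\end{lemma}
\begin{proof}
There are finitely many divisions. Each is valid on a relatively open subset of $\Delta$, and these subsets cover $\Delta$ by Lemma~\ref{lem:div}. A partition of unity gives, continuously in $\ell$, a distribution on divisions valid for $\ell$. Using this distribution, and defining $a$ and $\pi$ from $\ell$, put
\[
\Phi(\ell,\ell')=\sum_{x\notin T}a(x)\sum_v\pi_x(v)\,d_{\ell'}(x,v).
\]
This function is continuous on $\Delta\times\Delta$ and concave in $\ell'$.

We bound it on the diagonal. If $x$ is adjacent to a terminal $t$, then $r(x)\le\ell_{xt}$. For an edge $e=xy$ between non-terminals, $r(x)+r(y)\le4r(e)$ by (S2). So (S1) and (D2) give
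\[
\sum_{x\notin T}a(x)r(x)\le\delta k+4J\delta k+C_1\Lambda^3(12\gamma k+4J\delta k)=O(\Lambda^3\gamma k).
\]
By \eqref{eq:reach} and the choice of $C_0$, we get $\Phi(\ell,\ell)\le\eps k$.

The map sending $\ell$ to the set of maximizers of $\Phi(\ell,\cdot)$ has a closed graph and nonempty convex values. By Kakutani's theorem it has a fixed point $\ell$, and then $\Phi(\ell,\ell')\le\eps k$ for all $\ell'\in\Delta$. For this $\ell$, the function $\Phi(\ell,\cdot)$ is a minimum of finitely many linear functions, one for each choice of simple paths. The minimax theorem gives random paths for which the sum in the lemma is at most $\eps k$ on all of $\Delta$. Every length function of volume $k$ is at most twice a member of $\Delta$, and the lemma follows by scaling.
\end{proof}

From now on we fix $\ell$, the distribution and the paths from Lemma~\ref{lem:fixed}. We take $Z$, $\cL$ and $\psi$ from Lemma~\ref{lem:labels} for this $\ell$.

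\subsection{A Small Family of Bags}

\begin{lemma}\label{lem:bags}
There is a fixed family $\cB$ of subsets of $Z$, called bags, such that $|\cB|/k$ and the size of each bag are polylogarithmic, with the following property. Jointly with $\psi$, one can randomly assign a bag $B(x)\in\cB$ to each non-terminal $x$ so that always $\psi(x)\in B(x)$, and $\Pr[B(x)\ne B(y)]\le\alpha(x,y)$ for all adjacent non-terminals $x,y$.
\end{lemma}
\begin{proof}
For a vertex $v$, let $w(v)$ be a nearest vertex of $Z$. Given a division and a vertex $x$ in the part $R$, put
\[
A(x)=\bigcup_{v\in P(R)}\cL(w(v)).
\]
One division gives at most $k$ different sets $A(x)$, each of size at most $b'=100\Lambda^2b$. If a non-terminal $x$ is not exceptional, some $v\in P(R)$ has $d(x,v)<33r(x)$. Then $d(v,w(v))\le37r(x)$ and $d(x,w(v))\le70r(x)$. By (L2), $\psi(x)\in A(x)$.

Call a set $S\subseteq Z$ \emph{popular} if $|S|\le b'$ and there is a vertex $x_S$ with $\Pr[z\in A(x_S)]\ge1-\gamma$ for every $z\in S$. Fix one such $x_S$ for each popular set. Draw $m=O(b'\Lambda/\gamma^2)$ independent divisions, with sets $A_1(\cdot),\dots,A_m(\cdot)$. There are at most $b'(4k+1)^{b'}$ pairs $(S,z)$ with $S$ popular and $z\in S$. By Hoeffding's inequality, we can fix the $m$ divisions so that each such pair has $z\in A_i(x_S)$ for at least $(1-2\gamma)m$ indices $i$. Let $\cB$ consist of all the sets $A_i(x)$ and all singletons of $Z$. Then $|\cB|\le(m+4)k$.

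To define the assignment, draw $J$ fresh divisions and a uniform index $i\in\{1,\dots,m\}$, independently of each other and of $\psi$. Let $S(x)$ be the intersection of the $J$ fresh sets $A(x)$. Put $B_0(x)=A_i(x_{S(x)})$ if $S(x)$ is popular, and $B_0(x)=\emptyset$ otherwise. Finally, let $B(x)=B_0(x)$ if this set contains $\psi(x)$, and $B(x)=\{\psi(x)\}$ otherwise.

Condition on $\psi$. The event $\psi(x)\notin B_0(x)$ has three possible causes.
\begin{itemize}
\item The vertex $x$ is exceptional in a fresh division. This has probability at most $J\Pr[x\in U]$.
\item The set $S(x)$ is not popular. Then it contains some $z$ with $\Pr[z\in A(x)]<1-\gamma$. This has probability at most $4k(1-\gamma)^J\le\gamma$.
\item The set $S(x)$ is popular and contains $\psi(x)$, but $A_i(x_{S(x)})$ does not. This has probability at most $2\gamma$.
\end{itemize}
If no fresh division cuts the edge $xy$, then $B_0(x)=B_0(y)$. In that case $B(x)\ne B(y)$ requires both that $\psi(x)\ne\psi(y)$ and that one of these labels is missing from $B_0(x)$. Combining (L3) with the three bounds above, at $x$ and at $y$, gives $\alpha(x,y)$.
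\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Portals.}
For $z\in Z$, put $W_z(u)=\sum_v\mu(v)e^{-d(z,v)/u}$. If $z$ is a possible label of $x$, associate with $x$ and $z$ the \emph{portal}
\[
g=\big(z,\ \lfloor\log_2W_z(\tau(x))\rfloor\big).
\]
Portals will be new vertices. By (L1), the weights $e^{-d(z,v)/\tau(x)}$ and $e^{-d(x,v)/\tau(x)}$ agree within a factor $e$. So $e^{-2}\le W_z(\tau(x))\le2k$, and each $z$ has $O(\Lambda)$ portals.

Let $\tau_g$ be the least value $\tau(x)$ that gives the portal $g$. Let $\sigma_g$ be the distribution proportional to $\mu(v)e^{-d(z,v)/\tau_g}$. For every $x$ that gives $g$, we have $\tau_g\le\tau(x)$ and $W_z(\tau_g)\ge W_z(\tau(x))/2$. Hence
\begin{equation}\label{eq:dom}
\sigma_g(v)\le2e^2\pi_x(v)\le15\pi_x(v)\qquad\text{for all }v.
\end{equation}
Write $g(x)$ for the portal of $x$ and its label $\psi(x)$. For a terminal $t$, put $g(t)=t$.

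\paragraph{A random network.}
Draw $\psi$ and the bags $B(x)$. Independently, draw the paths $Q_{xv}$ and an \emph{anchor} $v_g\sim\sigma_g$ for each portal. Start with the terminals and the portals as isolated vertices. For each bag $B$, add a fresh copy $G_B$ of the subdivided graph, with all capacities zero. For each portal $g$ whose label lies in $B$, attach $g$ to the copy of $v_g$ in $G_B$ by a pendant edge, also of capacity zero. Then treat each edge $e=xy$ as follows.
\begin{enumerate}
\item If $x$ and $y$ are non-terminals with the same bag $B$, add capacity $c_e$ to the copy of $e$ in $G_B$.
\item Otherwise call $e$ \emph{broken}. If $g(x)\ne g(y)$, add capacity $c_e$ to a \emph{direct edge} between them. For each non-terminal end, say $x$, add capacity $c_e$ along the path $Q_{x,v_{g(x)}}$ in $G_{B(x)}$ and on the pendant edge from that copy to $g(x)$.
\end{enumerate}
Represent each non-terminal $x$ by its copy in $G_{B(x)}$. Every edge of $G$ has then been replaced by a walk with its own capacity, so the network routes all of $\D(G)$.

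There are finitely many outcomes. Scale each by its probability, and glue them all at the terminals and portals. The resulting network $H$ satisfies $\D(G)\subseteq\D(H)$.

\paragraph{Quality.}
Let $\ell'$ be any length function of $G$, with distance $d'$. Map $H$ to $G$ by fixing the terminals, sending each copy of a vertex to its original, and sending each portal $g$ to a fresh sample $v'_g\sim\sigma_g$. Give each edge of $H$ the expected $d'$-distance between the images of its ends. Distances between terminals in $H$ are then at least $d'$.

An unbroken edge $e$ contributes at most $c_e\ell'_e$ to the volume of an outcome. Consider a broken edge $e$. By the triangle inequality, the direct edge has length at most $\ell'_e$ plus $\EX d'(x,v'_{g(x)})$ for each non-terminal end $x$. The pendant edge used by $x$ has length at most $d'(x,v_{g(x)})+\EX d'(x,v'_{g(x)})$, and the path used by $x$ has length at most $\ell'(Q_{x,v_{g(x)}})$. Given $\psi$ and the bags, \eqref{eq:dom} bounds the expectation of each of these four terms for $x$ by $15\sum_v\pi_x(v)\EX\ell'(Q_{xv})$. By Lemma~\ref{lem:bags}, the expected capacity of the broken edges at $x$ is at most $a(x)$. Lemma~\ref{lem:fixed} now bounds the volume of $H$ by
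\[
\vol(\ell')+60\sum_{x\notin T}a(x)\sum_v\pi_x(v)\EX\ell'(Q_{xv})\le(1+120\eps)\vol(\ell').
\]
So $\|\cdot\|_H\le(1+120\eps)\|\cdot\|_G$.

\paragraph{Size.}
Declare the portals to be terminals. Fix a bag $B$. Over all outcomes, the copies $G_B$ with their pendant edges form a gluing of $K_h$-minor-free networks at $O(\Lambda|B|)$ portals. Theorem~\ref{thm:poly} replaces this gluing by a network with $(\log k)^{O(1)}f(h,\eps)$ vertices. Its number of edges has a bound of the same form. Do this for every bag. By the Composition Lemma, the quality remains $1+O(\eps)$.

It remains to count the direct edges. Let $x,y$ be adjacent non-terminals, and let $w\in Z$ be nearest to $x$. Then $d(y,w)\le14r(y)$ by (S2), so both $\psi(x)$ and $\psi(y)$ lie in $\cL(w)$. If $x$ is adjacent to a terminal $t$, then $\psi(x)\in\cL(t)$ by (S2) and (L2). Each list accounts for $O(\Lambda^3)$ portals, so there are $O(k\Lambda^6)$ distinct direct edges. There are $O(k\Lambda)$ portals, and $|\cB|/k$ is polylogarithmic. The total number of vertices and edges is therefore $k(\log k)^{O(1)}f(h,\eps)$. \qed

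\end{document}
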